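\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assum}{Assumption}
\newtheorem*{assumG}{Assumption G}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\veps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inn}[1]{\langle#1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Generic non-existence of breathers]{Determining modes and generic non-existence of breathers for nonlinear Klein--Gordon equations}
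\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Klein--Gordon equation on $\R^d$ with a generic analytic nonlinearity has no breather, that is, no exponentially localized solution which is periodic and non-constant in time. The dimension, the amplitude and the period are arbitrary, and no symmetry is imposed. The exceptional nonlinearities, such as that of the sine-Gordon equation, have infinite codimension. The proof uses a reduction similar to the high-frequency reconstruction of Laurent and Loyola, with the observation placed at spatial infinity, and verifies a Fermi golden rule of infinite rank for every breather. On the line, for a class that includes perturbations of the sine-Gordon and $\phi^4$ equations, no rate of decay has to be assumed. This confirms the long-standing expectation that breathers generically do not exist, which Gomide, Guardia, Seara and Zeng had established for small breathers on the line.
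\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article deals with solutions of conservative PDEs on $\R^d$ which oscillate periodically in time and send no energy to infinity. They are called breathers. We address two questions about them:
\begin{enumerate}
\item \textbf{Finite determination}: is a breather locally determined by finitely many of its modes?
\item \textbf{Generic non-existence}: does a typical equation have any breather at all?
\end{enumerate}
The second question is the main one, and we answer it by means of the first. Our reduction to finitely many modes parallels the method of Loyola \cite{Loy25}, which builds on work of Laurent and Loyola \cite{LL24} and of Hale and Raugel \cite{HR03}. If a solution is invisible from a region where the linear equation is observable, a Galerkin decomposition shows that its high frequencies are a function of its low frequencies, however large the solution is. In those works this fact yields analyticity in time. Here the region is spatial infinity, which every light ray reaches, and the reconstruction serves to count dimensions.

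We first state the results for the Klein--Gordon equation. The abstract statement behind them is given in Section \ref{s:absintro}.

\subsection{Main results on the nonlinear Klein--Gordon equation}
Let $d\geq 1$ and let $I$ be an open interval centered at $0$, possibly $\R$. Let $\mathcal F$ be the space of real functions $f\in C^\infty(I)$ with $f(0)=f'(0)=0$. For $f\in\mathcal F$ we consider
\begin{align}\label{eq:KG}
\partial_t^2u-\Delta u+u+f(u)=0,\qquad u:\R\times\R^d\to I.
\end{align}
A \emph{breather} is a continuous distributional solution of \eqref{eq:KG} which is periodic in $t$, is not independent of $t$, and satisfies
\begin{align}\label{eq:loc}
|u(t,x)|\leq Ce^{-\delta|x|}\quad\text{for some } C,\delta>0.
\end{align}
The classical examples, for $d=1$ and $f(s)=\sin s-s$, are
\begin{align*}
u(t,x)=4\arctan\Big(\frac{\kappa\sin\omega t}{\omega\cosh\kappa x}\Big),\qquad 0<\omega<1,\quad \kappa=\sqrt{1-\omega^2}.
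\end{align*}
Genericity will refer to any space of perturbations of the following type.

\begin{assumG}
$\G$ is a separable Fr\'echet space, continuously embedded in $\mathcal F$. For some $j_0\geq1$, it contains the monomials $p_j(s)=s^{2j+1}$ for all $j\geq j_0$.
\end{assumG}

One can take for $\G$ the space $\mathcal F$ itself, its entire elements, or its power series that converge absolutely on a given closed disc. In each case one may also require oddness, or vanishing to a prescribed order at $0$. Here is the main result.

\begin{theorem}\label{thm:main}
Let $d\geq1$ and $f_*\in\mathcal F$, and let $\G$ satisfy Assumption G.
\begin{enumerate}
\item There is a dense $G_\delta$ set $\mathcal R\subset\G$ such that, for every $g\in\mathcal R$ and every real $\veps\neq0$, equation \eqref{eq:KG} with $f=f_*+\veps g$ has no breather.
\item Let $(\eta_j)_{j\geq j_0}$ be independent real random variables with absolutely continuous laws, such that $g=\sum_j\eta_jp_j$ converges almost surely in $\G$. Then $g\in\mathcal R$ almost surely.
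\item Let $\ell\geq1$. For all $(g_1,\dots,g_\ell)$ in a dense $G_\delta$ subset of $\G^\ell$, none of the nonlinearities $f_*+\veps_1g_1+\dots+\veps_\ell g_\ell$, $\veps\in\R^\ell\setminus\{0\}$, admits a breather.
\end{enumerate}
\end{theorem}

The last assertion is what we mean by infinite codimension: breathers cannot be recovered by tuning finitely many generic parameters.

\subsubsection{Solutions without a prescribed rate of decay}
Condition \eqref{eq:loc} is usually automatic. Write $f(s)=c_2s^2+c_3s^3+O(s^4)$ and call $f$ \emph{softening} if
\begin{align}\label{eq:soft}
10c_2^2>9c_3.
\end{align}
This is the standard condition under which small breathers exist as formal series. It holds for the sine-Gordon equation, for the focusing cubic equation, and for the $\phi^4$ equation, where $f(s)=\frac32s^2+\frac12s^3$.

\begin{theorem}\label{thm:loc}
Let $f\in\mathcal F$ and let $u$ be a $T$-periodic solution of \eqref{eq:KG}. Then \eqref{eq:loc} holds in each of the following cases.
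\begin{enumerate}
\item[(A)] $d\geq1$, $T\notin2\pi\N$, and $u$ is globally Lipschitz and belongs to $H^1((0,T)\times\R^d)$.
\item[(B)] $d=1$, $f$ is softening or $T\notin2\pi\N$, and $x\mapsto(u,\partial_xu)(\cdot,x)$ is a continuous curve in $(H^1\times L^2)(\R/T\Z)$ which tends to $0$ as $|x|\to\infty$.
\end{enumerate}
\end{theorem}

Perturbations of order $s^4$ do not affect \eqref{eq:soft}, so the two theorems combine as follows.

\begin{corollary}\label{cor:main}
Suppose that the elements of $\G$ are $O(s^4)$ at $0$. Let $g\in\mathcal R$, $\veps\neq0$ and $f=f_*+\veps g$.
\begin{enumerate}
\item If $d=1$ and $f_*$ is softening, every time-periodic solution of \eqref{eq:KG} which tends to $0$ at infinity in the sense of {\rm(B)} is stationary.
\item In any dimension, every Lipschitz solution of finite energy with a period $T\notin2\pi\N$ is stationary.
\end{enumerate}
\end{corollary}

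\begin{remark}
These results do not decide the case of any single equation, such as $\phi^4$. Apart from case (B), they do not cover solutions with period in $2\pi\N$ that decay more slowly than every exponential. For those periods one harmonic lies at the threshold of the continuous spectrum.
\end{remark}

\subsubsection{Literature on breathers}
On the line, one may regard $x$ as the evolution variable. A breather is then a homoclinic orbit in an infinite-dimensional space of periodic functions, while the stable and unstable manifolds of $0$ have finite dimension; see Weinstein \cite{Wei85}. For this reason, breathers have been expected since the 1980s to be absent from typical equations. Segur and Kruskal \cite{SK87} supported this by formal asymptotics for small solutions of the $\phi^4$ equation.

Rigorous results are of three kinds. First, there are constraints on the period. Coron \cite{Cor82} showed that it is at least $2\pi$ when $d=1$, and Pyke and Sigal \cite{PS97} obtained constraints and exponential bounds in higher dimensions. Second, there are results on the persistence of given breathers. Birnir, McKean and Weinstein \cite{BMW94} and Denzler \cite{Den93} proved rigidity theorems for the sine-Gordon family; see also Kichenassamy \cite{Kic91}. Sigal \cite{Sig93} showed that periodic solutions are destroyed by perturbations satisfying a nonlinear Fermi golden rule. The same mechanism underlies the radiation damping of Soffer and Weinstein \cite{SW99}.

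Third, there are results at small amplitude. Kowalczyk, Martel and Mu\~noz \cite{KMM17} excluded small odd breathers. The work closest to ours is that of Gomide, Guardia, Seara and Zeng \cite{GGSZ25}. For $d=1$ and $f(s)=-\frac13s^3+g(s)$, with $g$ odd, analytic and $O(s^5)$, they computed the exponentially small splitting of the invariant manifolds. They deduced that small single-bump breathers do not exist when a Stokes constant is nonzero, and that this holds for generic $g$. Corollary \ref{cor:main} applies to that class and removes the restrictions on size and shape. It does not provide their asymptotic formula or their explicit criterion. To the best of our knowledge, generic non-existence at all amplitudes was not known in any dimension.

The setting matters. Breathers exist in suitable periodic media \cite{BCLS11}, and there are periodic solutions on $\R^3$ which decay too slowly to have finite energy \cite{Sch20}.

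The difficulty at large amplitude is that the Fermi golden rule must be checked for an unknown solution, using only perturbations that are functions of $u$. We check it in the tail. Far from the origin every breather has a universal form, and the radiation emitted there by a perturbation $g(u)$ is expressed through Gamma functions that never vanish.

\subsection{Abstract frequency-based reduction}\label{s:absintro}
Let $X\hookrightarrow H$ and $Y\hookrightarrow\widetilde Y$ be real separable Hilbert spaces, the first embedding being compact. Let $J$ be a compact interval and let $\K\subset X$ be a set which is compact for the topology of $H$. We always give $\K$ this topology. Let $\G$ be a separable Fr\'echet space with a distinguished sequence $(p_j)$. We denote by $\Sigma$ the set of solutions of
\begin{align}\label{eq:abs}
A_\omega U+F(U,g)=0,\qquad(\omega,U,g)\in J\times\K\times\G.
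\end{align}
The first assumption is an observability inequality in which the observation vanishes.

\begin{assum}\label{as:1}
The map $\omega\mapsto A_\omega\in\mathcal L(H,\widetilde Y)$ is continuous and $A_\omega\K\subset Y$. There is $C_0$ such that, for $U,U'\in\K$ and $\omega,\omega'\in J$,
\begin{align*}
\norm{U-U'}_X\leq C_0\norm{A_\omega(U-U')}_Y,\qquad\norm{(A_\omega-A_{\omega'})U}_Y\leq C_0|\omega-\omega'|.
\end{align*}
\end{assum}

\begin{assum}\label{as:2}
The map $F:\K\times\G\to Y$ is continuous, and $F(U,g)=F(U,0)+B(U)g$ with $B(U)$ linear. There is a continuous map $D:\K\times\K\times\G\to\mathcal L(H,Y)$ such that
\begin{align*}
F(U,g)-F(U',g)=D(U,U',g)(U-U').
\end{align*}
\end{assum}

The last assumption is a Fermi golden rule of infinite rank.

\begin{assum}\label{as:3}
For each $(\omega,U,g)\in\Sigma$, the vectors $B(U)p_j$ span an infinite-dimensional space modulo the subspace $\big(A_\omega+D(U,U,g)\big)X$ of $\widetilde Y$.
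\end{assum}

We call a closed set $\mathcal B\subset\G^\ell$ \emph{thin} if there are an index $m$ and a nonzero space $\E$, spanned by finitely many $p_j$, such that
\begin{align*}
\{p\in\E\ |\ (g_1,\dots,g_m+p,\dots,g_\ell)\in\mathcal B\}
\end{align*}
has Lebesgue measure zero in $\E$ for every $(g_1,\dots,g_\ell)\in\G^\ell$. A thin set has empty interior.

\begin{theorem}\label{thm:abs}
Let Assumptions \ref{as:1}, \ref{as:2} and \ref{as:3} hold, and let $\ell\geq1$. Consider the tuples $(g_1,\dots,g_\ell)\in\G^\ell$ for which \eqref{eq:abs} has a solution with $g=\sum_i\veps_ig_i$ for some $\veps\in\R^\ell\setminus\{0\}$. They form a countable union of thin sets.
\end{theorem}

In \cite{Loy25} the low-frequency input is a function of time. In our application time is periodic and is included in the Galerkin decomposition, so the input is a vector of finite dimension. The final count is in the spirit of transversality theorems for maps of index $-\infty$, as in Henry \cite{Hen05}. We use only Lipschitz estimates between solutions, which avoids the loss of derivatives caused by varying the period.

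\subsection{Outline of the article}
Theorem \ref{thm:abs} is proved in Section \ref{s:abs}. In Section \ref{s:KG} we check its assumptions for \eqref{eq:KG} and prove Theorems \ref{thm:main} and \ref{thm:loc}. Appendix \ref{s:app} contains two division lemmas and the classical facts on the Helmholtz equation that we use.

\subsubsection*{Notation}
We write $\T=\R/2\pi\Z$, $\inn{x}=(1+|x|^2)^{1/2}$, and $x=r\nu$ with $r=|x|$ and $\nu\in S^{d-1}$. The sphere $S^0$ carries the counting measure. On $\R^d$ or $\T\times\R^d$, the space $L^2_\delta$ has the norm $\norm{e^{\delta|x|}W}_{L^2}$, and $H^s_\delta$ consists of the functions whose derivatives of order at most $s$ lie in $L^2_\delta$. If $w\in L^2_\delta(\R^d)$ with $\delta>0$, then $\widehat w(\zeta)=\int e^{-ix\cdot\zeta}w\,dx$ is holomorphic in the tube $\mathcal T_\delta=\{\zeta\in\C^d\ |\ |\Im\zeta|<\delta\}$.

\section{Abstract finite-dimensional reduction}\label{s:abs}

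\subsection{Sketch of the strategy}
Fix an orthonormal basis of $H$. Let $\mathcal P_n$ be the projection onto its first $n$ elements and let $\mathcal Q_n=\mathrm{Id}-\mathcal P_n$. Near a given solution, Assumptions \ref{as:1} and \ref{as:2} show that $\mathcal Q_nU$ is a Lipschitz function of $\mathcal P_nU$, $\omega$ and $g$, for some $n$. With $n$ now fixed, Assumption \ref{as:3} lets us move any finite number of coordinates of $g$ from the input of this reconstruction to its output. Once there are more outputs than inputs, these coordinates are confined to a null set.

Everything rests on one identity. If $(\omega,U,g)$ and $(\omega',U',g')$ belong to $\Sigma$, then $W=U-U'$ satisfies
\begin{align}\label{eq:diff}
A_\omega W+D(U,U',g)W+B(U')(g-g')+(A_\omega-A_{\omega'})U'=0.
\end{align}
Note also that $\Sigma$ is closed in the separable metrizable space $J\times\K\times\G$.

\subsection{Finite determining modes}
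The next statement is the counterpart of the finite determining modes property in \cite{Loy25}.

\begin{proposition}\label{prop:det}
Let $z_0\in\Sigma$. There are $n\in\N$, $C>0$ and a neighborhood of $z_0$ in $\Sigma$, any two points of which satisfy
\begin{align}\label{eq:det}
\norm{U-U'}_X\leq C\big(\norm{\mathcal P_n(U-U')}_H+|\omega-\omega'|+\norm{B(U')(g-g')}_Y\big).
\end{align}
\end{proposition}

\begin{proof}
Choose the neighborhood so that $\norm{D(U,U',g)}\leq C_1$ on it. By \eqref{eq:diff} and Assumption \ref{as:1},
\begin{align*}
\norm{W}_X\leq C_0C_1\big(\norm{\mathcal P_nW}_H+\norm{\mathcal Q_nW}_H\big)+C_0\norm{B(U')(g-g')}_Y+C_0^2|\omega-\omega'|.
\end{align*}
Since $X\hookrightarrow H$ is compact, $\norm{\mathcal Q_n}_{\mathcal L(X,H)}\to0$. For large $n$ the term containing $\mathcal Q_nW$ is therefore absorbed by the left-hand side.
\end{proof}

\subsection{Reconstruction of the nonlinearity}

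\begin{proposition}\label{prop:rec}
Let $z_0$ and $n$ be as in Proposition \ref{prop:det}, and let $M\geq1$. There are a space $\E$ of dimension $M$ spanned by some of the $p_j$, a constant $C$ and a closed neighborhood $\mathcal O$ of $z_0$ in $\Sigma$ with the following property. For any two points of $\mathcal O$ and any decomposition $g-g'=p+h$ with $p\in\E$ and $h\in\G$,
\begin{align}\label{eq:rec}
|p|\leq C\big(\norm{\mathcal P_n(U-U')}_H+|\omega-\omega'|+\norm{B(U')h}_Y\big),
\end{align}
where $|\cdot|$ is a fixed norm on $\E$.
\end{proposition}

\begin{proof}
Write $z_0=(\omega_0,U_0,g_0)$ and $L_0=A_{\omega_0}+D(U_0,U_0,g_0)$. By Assumption \ref{as:3} we can choose $\E$ so that $B(U_0)p\notin L_0X$ for all nonzero $p\in\E$.

Suppose that no $C$ and $\mathcal O$ work. Then there are two sequences of solutions converging to $z_0$, and decompositions $g_i-g_i'=p^{(i)}+h_i$ with $p^{(i)}\neq0$, for which the parenthesis in \eqref{eq:rec} is $o(|p^{(i)}|)$. As $\K$ is compact, $\norm{B(U_i')p^{(i)}}_Y\leq C|p^{(i)}|$. Hence $W_i=(U_i-U_i')/|p^{(i)}|$ is bounded in $X$, by \eqref{eq:det}. Along a subsequence, $W_i$ converges to some $W$ weakly in $X$ and strongly in $H$, and $p^{(i)}/|p^{(i)}|$ converges to a unit vector $p\in\E$.

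Divide \eqref{eq:diff} by $|p^{(i)}|$ and pass to the limit in $\widetilde Y$. This gives $L_0W+B(U_0)p=0$, contrary to the choice of $\E$.
\end{proof}

\subsection{Size of the exceptional set}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
At each point of $\Sigma$, apply Proposition \ref{prop:rec} with $M=n+\ell+2$. Countably many of the resulting neighborhoods cover $\Sigma$. Fix one of them, $\mathcal O$, together with $K\geq1$ and $m\in\{1,\dots,\ell\}$. Let $\mathcal B$ be the set of tuples such that $(\omega,U,\sum_i\veps_ig_i)\in\mathcal O$ for some $(\omega,U)$ and some $\veps$ with $|\veps|\leq K$ and $|\veps_m|\geq1/K$. The set in the theorem is a countable union of such sets, so it suffices to show that $\mathcal B$ is thin.

The set $\mathcal B$ is closed, because $(\omega,U,\veps)$ ranges over a compact set. Now fix $(g_1,\dots,g_\ell)$. For each $p\in\E$ such that $(g_1,\dots,g_m+p,\dots,g_\ell)\in\mathcal B$, select a corresponding triple $(\omega,U,\veps)$. For two such elements $p$ and $p'$, apply \eqref{eq:rec} with $h=\sum_i(\veps_i-\veps_i')g_i$ to get
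\begin{align*}
|\veps_mp-\veps_m'p'|\leq C\big(\norm{\mathcal P_n(U-U')}_H+|\omega-\omega'|+|\veps-\veps'|\big).
\end{align*}
Thus $\veps_mp$ is a Lipschitz function of $(\mathcal P_nU,\omega,\veps)$, defined on a bounded subset of $\R^{n+1+\ell}$. The same holds for $p$, since $|\veps_m|\geq1/K$. As $\dim\E>n+1+\ell$, the image of this function has measure zero.
\end{proof}

\section{Applications to the nonlinear Klein--Gordon equation}\label{s:KG}

\subsection{Preliminaries}
A solution of period $T=2\pi/\omega$ can be written as $u(t,x)=U(\omega t,x)$, where the \emph{profile} $U$ solves
\begin{align}\label{eq:prof}
A_\omega U+f(U)=0\quad\text{on }\T\times\R^d,\qquad A_\omega=\omega^2\partial_\theta^2-\Delta+1.
\end{align}
We expand functions in harmonics, $W=\sum_{n\in\Z}W_n(x)e^{in\theta}$. On the $n$-th harmonic, $A_\omega$ acts as
\begin{align*}
-\Delta-E_n,\qquad E_n=n^2\omega^2-1.
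\end{align*}
When $E_n>0$ we set $\xi_n=\sqrt{E_n}$. Some $E_n$ vanishes exactly when $T\in2\pi\N$.

\subsection{Observability and propagation of regularity}
An exponentially decaying function has no radiation field. The following inequality controls such a function with a gain of one derivative.

\begin{proposition}\label{prop:obs}
Let $0\leq\delta'<\delta$ and let $J\subset(0,\infty)$ be compact. There is $C$ such that
\begin{align*}
\norm{W}_{H^1_{\delta'}}\leq C\norm{A_\omega W}_{L^2_\delta}
\end{align*}
whenever $\omega\in J$ and both $W$ and $A_\omega W$ belong to $L^2_\delta(\T\times\R^d)$.
\end{proposition}

\begin{proof}
Let $F=A_\omega W$. The quotient $\widehat F_n/(\zeta\cdot\zeta-E_n)=\widehat W_n$ is holomorphic in $\mathcal T_\delta$. Apply Lemma \ref{lem:div}, note that $\inn{E_n}\geq c\inn{n}^2$ for $\omega\in J$, and sum over $n$.
\end{proof}

\begin{corollary}\label{cor:reg}
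The profile $U$ of a breather is smooth. There is $\delta_0>0$ such that $U$ and all its derivatives are $O(e^{-\delta_0|x|})$.
\end{corollary}

\begin{proof}
For some $\delta_1>0$ we have $U\in L^2_\delta$ for all $\delta<\delta_1$. Suppose that $U\in H^s_\delta$ for all $\delta<\delta_1$. The values of $U$ stay in a compact subset of $I$. Moser's composition estimate, applied on each set $\T\times Q$ with $Q$ a unit cube, gives $f(U)\in H^s_\delta$. Proposition \ref{prop:obs}, applied to the derivatives of $U$ of order $s$, then gives $U\in H^{s+1}_\delta$ for all $\delta<\delta_1$. We conclude by induction and Sobolev embedding.
\end{proof}

\subsection{Unique continuation and the tail of a breather}
In this subsection and the next, $U$ is the profile of a breather and $V=f'(U)$, so that $V=O(e^{-\delta_0|x|})$.

An \emph{end} is a connected component $S$ of $S^{d-1}$. Given an end, we set $\chi=1$ if $d\geq2$. If $d=1$, we let $\chi(x)$ be a smooth function equal to $1$ far out in the direction $S$ and to $0$ far out in the opposite direction. We define the rate of decay
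\begin{align*}
\varrho(W)=\sup\{\delta\ |\ \chi W\in L^2_\delta\}.
\end{align*}
Suppose that $W$ is bounded together with all its derivatives. Interpolation on the sets $\T\times Q$ then shows that $\chi W$ and all its derivatives are $O(e^{-\delta|x|})$ for every $\delta<\varrho(W)$. We use this without further mention.

\begin{lemma}\label{lem:ucp}
At each end, $\varrho(\partial_\theta U)<\infty$.
\end{lemma}

\begin{proof}
The function $Z=\partial_\theta U$ is nonzero and solves $(A_\omega+V)Z=0$. Suppose that $\varrho(Z)=\infty$. If $d=1$ we may assume that $S=\{1\}$. For every $\tau\geq2$, the function $y=e^{\tau x_1}Z$ then decays exponentially with all its derivatives. After a Fourier transform in $(\theta,x_2,\dots,x_d)$, the operator $e^{\tau x_1}A_\omega e^{-\tau x_1}$ becomes
\begin{align*}
-(\partial_1-\tau-\mu)(\partial_1-\tau+\mu),\qquad\mu^2=|\xi'|^2-E_n,\quad\Re\mu\geq0.
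\end{align*}
For a Schwartz function $v$ on $\R$ and $\lambda\in\C$ we have
\begin{align*}
\norm{v}_{L^\infty}\leq\norm{v'-\lambda v}_{L^1},\qquad\text{and}\qquad\norm{\inn{x}v}_{L^2}\leq\frac2\tau\norm{\inn{x}(v'-\lambda v)}_{L^2}\ \text{ if }\Re\lambda\geq\tau.
\end{align*}
The first inequality follows by integrating from $+\infty$ or from $-\infty$, according to the sign of $\Re\lambda$. The second follows by multiplying by $\inn{x}^2\overline v$. Applying one of them to each factor, we obtain
\begin{align*}
\norm{\inn{x_1}^{-1}y}_{L^2}\leq\frac C\tau\norm{\inn{x_1}Vy}_{L^2}\leq\frac{C'}\tau\norm{\inn{x_1}^{-1}y}_{L^2}.
\end{align*}
For large $\tau$ this forces $Z=0$, a contradiction.
\end{proof}

The next proposition says that the tail is dominated by a single oscillating harmonic. The identification of the rate of decay is analogous to the results of \cite{FH82,Cor82,PS97}.

\begin{proposition}\label{prop:tail}
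For each end $S$ there are an integer $k\geq1$ with $k\omega<1$ and a continuous function $a:S\to\C$, nonzero almost everywhere, such that, with $\kappa=\sqrt{1-k^2\omega^2}$,
\begin{align}\label{eq:tail}
\lim_{r\to\infty}r^{\frac{d-1}2}e^{\kappa r}U(\theta,r\nu)=\Re\big(a(\nu)e^{ik\theta}\big),\qquad\theta\in\T,\ \nu\in S.
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1. The oscillating part.} Let $Z=\partial_\theta U$ and $\kappa=\varrho(Z)\in(0,\infty)$. The function
\begin{align*}
F=A_\omega(\chi Z)=-\chi VZ+[A_\omega,\chi]Z
\end{align*}
belongs to $L^2_\delta$ for some $\delta>\kappa$. Decrease $\delta$ so that no $E_n$ lies in $(-\delta^2,-\kappa^2)$. By Lemmas \ref{lem:div} and \ref{lem:ext}, the sum of the harmonics of $Z$ with $E_n\neq-\kappa^2$ has rate larger than $\kappa$. Hence $E_k=-\kappa^2$ for some $k\geq0$, and the conjugate harmonics $Z_{\pm k}$ have rate exactly $\kappa$. Since $Z_0=0$, we have $k\geq1$ and $\kappa<1$.

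The function $\nu\mapsto\widehat F_k(i\kappa\nu)$ does not vanish identically on $S^{d-1}$. Otherwise the same two lemmas would give $\varrho(Z_k)>\kappa$. Now $\chi Z_k=(-\Delta+\kappa^2)^{-1}F_k$. The kernel of this operator is locally integrable and is asymptotic to $c\,r^{-(d-1)/2}e^{-\kappa r}$, with $c>0$. As $F_k$ decays at a rate larger than $\kappa$, it follows that
\begin{align*}
\lim_{r\to\infty}r^{\frac{d-1}2}e^{\kappa r}(\chi Z_k)(r\nu)=c\int e^{\kappa\nu\cdot y}F_k(y)\,dy=c\,\widehat F_k(i\kappa\nu).
\end{align*}
If $d\geq2$, this limit is real analytic on a connected sphere, hence nonzero almost everywhere. If $d=1$, it vanishes at the opposite end because of $\chi$, so it is nonzero on $S$. Integrating in $\theta$, we obtain \eqref{eq:tail} for $U-U_0$, with $a(\nu)=2c\widehat F_k(i\kappa\nu)/(ik)$.

\emph{Step 2. The mean.} Up to a compactly supported term, $(1-\Delta)(\chi U_0)$ equals $-\chi f(U)_0$. Since $f(s)=O(s^2)$, this gives
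\begin{align*}
\varrho(U_0)\geq\min\{1,2\varrho(U)\}=\min\{1,2\kappa,2\varrho(U_0)\}.
\end{align*}
As $\varrho(U_0)>0$, we deduce that $\varrho(U_0)\geq\min\{1,2\kappa\}>\kappa$. So $U_0$ does not contribute to \eqref{eq:tail}.
\end{proof}

\subsection{The Fermi golden rule}
We now verify Assumption \ref{as:3}. As in \cite{Sig93,Den93,BMW94}, the obstructions are obtained by pairing the perturbation with radiating solutions of the linearized equation.

\begin{proposition}\label{prop:fgr}
Let $\delta>0$ and $j_0\geq1$. The functions $U^{2j+1}$, $j\geq j_0$, span an infinite-dimensional space modulo $(A_\omega+V)H^1_\delta$.
\end{proposition}

For $s\in\R$ and $z\in\C$ we write $s^{[z]}=\sgn(s)|s|^z$, with $0^{[z]}=0$. For $0<\sigma\leq1$ and $\tau>0$ we set
\begin{align*}
\norm{\phi}_*^2=\sup_{R\geq1}\frac1R\int_{\T\times\{|x|<R\}}|\phi|^2,\qquad
\Lambda_{\sigma,\tau}(\phi)=\sigma^{\frac{d+1}2-i\tau\frac{d-1}2}\int_{\T\times\R^d}U^{[\sigma+i\tau]}\phi.
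\end{align*}
As $\sigma\to0$, this functional sees only the tail of $U$. We evaluate it on the spherical waves
\begin{align*}
\Psi_{b,n,\xi}(\theta,r\nu)=\mathbf 1_{r\geq1}\,r^{-\frac{d-1}2}\,b(\nu)\,e^{i(\xi r-n\theta)},\qquad b\in L^\infty(S^{d-1}),\ n\in\Z,\ \xi\in\R.
\end{align*}

\begin{lemma}\label{lem:mellin}
Let $\tau>0$.
\begin{enumerate}
\item We have $|\Lambda_{\sigma,\tau}(\phi)|\leq C\norm{\phi}_*$ uniformly in $\sigma$. If $\phi\in L^2$, then $\Lambda_{\sigma,\tau}(\phi)\to0$ as $\sigma\to0$.
\item Let $b$ be supported in an end $S$, and let $k$, $\kappa$, $a$ be as in Proposition \ref{prop:tail}. If $\xi\neq\kappa\tau$, then $\Lambda_{\sigma,\tau}(\Psi_{b,n,\xi})\to0$. If $\xi=\kappa\tau$ and $n=mk$ with $m$ odd, then
\begin{align*}
\lim_{\sigma\to0}\Lambda_{\sigma,\tau}(\Psi_{b,n,\xi})=c\int_Sb\,|a|^{i\tau}\Big(\frac a{|a|}\Big)^md\nu,
\end{align*}
with a constant $c\neq0$ independent of $b$.
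\end{enumerate}
\end{lemma}

\begin{proof}
We have $|U|^\sigma\leq Ce^{-\delta_0\sigma r}$. For $R\geq1$, the Cauchy--Schwarz inequality gives $\int_{|x|<R}|\phi|\leq CR^{(d+1)/2}\norm{\phi}_*$. These two facts imply the uniform bound. The limit in (1) is clear for compactly supported $\phi\in L^2$, and follows in general by density.

For (2), substitute $r=\rho/\sigma$ and set $\alpha=\Re(a(\nu)e^{ik\theta})$. This function is nonzero almost everywhere on $\T\times S$. Where it is nonzero, \eqref{eq:tail} gives, for fixed $\rho>0$,
\begin{align*}
U^{[\sigma+i\tau]}=e^{-\kappa\rho}\,e^{-i\kappa\tau\rho/\sigma}\,(\rho/\sigma)^{-i\tau\frac{d-1}2}\big(\alpha^{[i\tau]}+o(1)\big).
\end{align*}
The left-hand side is bounded by $Ce^{-\delta_0\rho}$. By dominated convergence,
\begin{align*}
\Lambda_{\sigma,\tau}(\Psi_{b,n,\xi})=\int_0^\infty\rho^{(1-i\tau)\frac{d-1}2}e^{-\kappa\rho}e^{i(\xi-\kappa\tau)\rho/\sigma}d\rho\ \int_S\int_\T\alpha^{[i\tau]}\,b\,e^{-in\theta}\,d\theta\,d\nu+o(1).
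\end{align*}
If $\xi\neq\kappa\tau$, the first factor tends to $0$ by the Riemann--Lebesgue lemma. If $\xi=\kappa\tau$, it equals $\Gamma(w)\kappa^{-w}\neq0$, where $w=1+(1-i\tau)\frac{d-1}2$. For $n=mk$ with $m$ odd, the change of variable $\theta\mapsto k\theta+\arg a$ gives
\begin{align*}
\int_\T\alpha^{[i\tau]}e^{-in\theta}d\theta=4|a|^{i\tau}\Big(\frac a{|a|}\Big)^m\int_0^{\pi/2}(\cos\theta)^{i\tau}\cos(m\theta)\,d\theta.
\end{align*}
Finally, we use Cauchy's beta integral
\begin{align*}
\int_0^{\pi/2}(\cos\theta)^z\cos(m\theta)\,d\theta=\frac{\pi\,\Gamma(1+z)}{2^{1+z}\,\Gamma\big(1+\frac{z+m}2\big)\,\Gamma\big(1+\frac{z-m}2\big)},\qquad\Re z>-1.
\end{align*}
It is nonzero at $z=i\tau$, because $\Gamma$ has no zeros and only real poles.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fgr}]
\emph{Step 1. Free waves.} Fix an end $S$, with its $k$, $\kappa$ and $a$. Let $\mathcal M$ be the infinite set of odd integers $m$ with $mk\omega>1$. For $m\in\mathcal M$ set $\tau_m=\xi_{mk}/\kappa$. These numbers are positive and distinct. Choose $b_m\in C^\infty(S^{d-1})$, supported in $S$, such that
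\begin{align}\label{eq:bm}
\int_Sb_m\,|a|^{i\tau_m}\Big(\frac a{|a|}\Big)^md\nu\neq0.
\end{align}
For a finitely supported complex sequence $\beta=(\beta_m)_{m\in\mathcal M}$, the function
\begin{align*}
\phi^0_\beta(\theta,x)=\sum_m\beta_m\,e^{-imk\theta}\int_{S^{d-1}}e^{i\xi_{mk}x\cdot\nu}\,b_m(\nu)\,d\nu
\end{align*}
is bounded and solves $A_\omega\phi^0_\beta=0$. By \eqref{eq:herg}, it is the sum of nonzero multiples of the waves $\beta_m\Psi_{b_m,mk,\xi_{mk}}$, of finitely many waves $\Psi_{b,n,\xi}$ with $\xi<0$, and of a function in $L^2$. A wave with $\xi<0$ contributes nothing to the limit in Lemma \ref{lem:mellin}, at any end. Together with \eqref{eq:bm}, this gives constants $C_m\neq0$ such that
\begin{align}\label{eq:free}
\lim_{\sigma\to0}\Lambda_{\sigma,\tau_m}(\phi^0_\beta)=C_m\beta_m,\qquad m\in\mathcal M.
\end{align}

\emph{Step 2. Solutions of the linearized equation.} Let $G_n$ be convolution with a fundamental solution of $-\Delta-E_n$. We take the decaying one if $E_n<0$ and the Newtonian one if $E_n=0$. If $E_n>0$ we take $G_n=G^{\xi_n}$, as in Section \ref{s:helm}; it behaves like $e^{-i\xi_nr}$ whatever the sign of $n$. Let $G$ act as $G_n$ on the $n$-th harmonic, and set $\gamma=\delta_0/2$.

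The kernel of $G_n$ is locally integrable and grows at most polynomially. Hence $G_n$ is bounded from $L^2_\gamma$ to $H^2_{-\gamma/2}$, and compact from $L^2_\gamma$ to $L^2_{-\gamma}$. By \eqref{eq:AH}, its norm between the last two spaces tends to $0$ as $|n|\to\infty$. Therefore $VG$ is compact on $L^2_\gamma(\T\times\R^d)$, and the range of $\mathrm{Id}+VG$ has finite codimension.

Consequently, for $\beta$ in a subspace $\mathcal N$ of finite codimension, there is $\psi\in L^2_\gamma$, depending linearly on $\beta$, such that $\psi+VG\psi=V\phi^0_\beta$. Imposing finitely many more linear conditions on $\beta$, we may also assume that
\begin{align}\label{eq:mom}
\int\psi_n\,dx=0\quad\text{and}\quad\int x\,\psi_n\,dx=0\qquad\text{whenever }E_n=0.
\end{align}
The space $\mathcal N$ is infinite-dimensional. For $\beta\in\mathcal N$, the function $\phi_\beta=\phi^0_\beta-G\psi$ satisfies $V\phi_\beta=\psi$, and hence
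\begin{align*}
(A_\omega+V)\phi_\beta=0.
\end{align*}

We claim that $G\psi$ does not change the limit \eqref{eq:free}. Its finitely many harmonics with $E_n\leq0$ lie in $L^2$; when $E_n=0$ this follows from \eqref{eq:mom}. By \eqref{eq:AH}, the sum of the others is a limit, in the norm $\norm{\cdot}_*$, of finite sums of terms $e^{in\theta}G_nh$ with $h\in C_c^\infty(\R^d)$. By \eqref{eq:far}, each such term is a spherical wave with $\xi<0$ plus a function in $L^2$. Lemma \ref{lem:mellin} proves the claim. Thus $\norm{\phi_\beta}_*<\infty$ and
\begin{align}\label{eq:full}
\lim_{\sigma\to0}\Lambda_{\sigma,\tau_m}(\phi_\beta)=C_m\beta_m,\qquad m\in\mathcal M,\ \beta\in\mathcal N.
\end{align}

\emph{Step 3. Conclusion.} Let $W\in H^1_\delta$ be such that $(A_\omega+V)W$ is a linear combination of the $U^{2j+1}$. Both $W$ and $A_\omega W$ then lie in $L^2_{\delta'}$ for some $\delta'>0$. Integrating by parts on each harmonic and summing, we get
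\begin{align*}
\int\phi_\beta\,(A_\omega+V)W=0,\qquad\beta\in\mathcal N.
\end{align*}
Suppose that the proposition is false. Then the linear forms $\beta\mapsto\int U^{2j+1}\phi_\beta$, $j\geq j_0$, span a finite-dimensional space. So they all vanish at some nonzero $\beta\in\mathcal N$.

An odd continuous function $h$ which vanishes near $0$ can be written as $s^{2j_0+1}\widetilde h(s^2)$, with $\widetilde h$ continuous. Since $U^{2j_0+1}\phi_\beta$ is integrable, the Weierstrass theorem gives $\int h(U)\phi_\beta=0$. By dominated convergence, the same holds for $h(s)=s^{[z]}$ when $\Re z>0$. Hence $\Lambda_{\sigma,\tau}(\phi_\beta)=0$ for all $\sigma$ and $\tau$. By \eqref{eq:full} we get $\beta=0$, a contradiction.
\end{proof}

\subsection{Generic non-existence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(I_K)_{K\geq1}$ be an increasing sequence of compact intervals which contain $0$ and exhaust $I$. Fix $K$ and set $\delta=1/K$ and $J=[1/K,K]$. On $\T\times\R^d$ take
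\begin{align*}
X=H^1_\delta,\qquad H=L^2,\qquad Y=L^2_{2\delta},\qquad\widetilde Y=H^{-2}.
\end{align*}
The embedding $X\hookrightarrow H$ is compact. Let $\K$ be the set of $U\in W^{2,\infty}(\T\times\R^d)$ with values in $I_K$ such that
\begin{align*}
|\partial^\alpha U|\leq Ke^{-3\delta|x|}\ \text{ for }|\alpha|\leq2,\qquad\norm{\partial_\theta U}_{L^2}\geq\delta.
\end{align*}
By the Arzel\`a--Ascoli theorem, $\K$ is compact in $H$. Moreover, convergence in $\K$ implies convergence in $H^1$ and in the norm $\sup e^{5\delta|x|/2}|U|$. Set $F(U,g)=(f_*+g)(U)$, so that $B(U)g=g(U)$.

Assumption \ref{as:1} follows from Proposition \ref{prop:obs} and the bound on $\partial_\theta^2U$. In Assumption \ref{as:2}, the operator $D(U,U',g)$ is multiplication by
\begin{align*}
\int_0^1(f_*+g)'\big(U'+s(U-U')\big)\,ds.
\end{align*}
The continuity of $F$ and $D$ follows from the weighted uniform convergence above, because $f_*+g\in\mathcal F$ and $\G$ embeds continuously in $C^\infty(I)$. Every element of $\Sigma$ gives a breather, so Assumption \ref{as:3} is Proposition \ref{prop:fgr}. Thus Theorem \ref{thm:abs} applies.

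By Corollary \ref{cor:reg}, the frequency and the profile of any breather belong to $J\times\K$ for some $K$. Taking the union over $K$, we find that the tuples for which the conclusion of (3) fails form a countable union of thin sets. Baire's theorem gives (3), and (1) is the case $\ell=1$.

For (2), let $\mathcal B\subset\G$ be thin, with associated space $\E$. Condition on the variables $\eta_j$ with $p_j\notin\E$. The remaining ones have a joint density, so $g\in\mathcal B$ has probability zero by Fubini's theorem.
\end{proof}

\subsection{Exponential localization}
It remains to prove Theorem \ref{thm:loc}. In case (A) we use a virial argument in the style of \cite{FH82}. In case (B) we use the Hamiltonian of the evolution in $x$, as in \cite{Cor82,GGSZ25}. We write $\Phi(s)=\int_0^sf$.

\begin{proof}[Proof of Theorem \ref{thm:loc}, case {\rm(A)}]
Here $e_0=\inf_n|E_n|>0$. Since $U$ is Lipschitz and square integrable, $\eta(x)=\sup_\theta|U(\theta,x)|$ tends to $0$ at infinity.

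\emph{Step 1. Polynomial decay.} For $N\geq1$ and $0<\veps\leq1$, let $m=\inn{x}^{2N}(1+\veps\inn{x}^2)^{-N}$. This weight is radial, increasing and bounded. It satisfies $|\partial^\alpha m|\leq C_\alpha\inn{x}^{-|\alpha|}m$ uniformly in $\veps$. Let $b=mx$. Multiplying \eqref{eq:prof} by $b\cdot\nabla U+\frac12(\dv b)U$ gives
\begin{align*}
\int\sum_{i,j}\partial_ib_j\,\partial_iU\,\partial_jU=\frac14\int(\Delta\dv b)\,U^2+\int(\dv b)\Big(\Phi(U)-\frac12Uf(U)\Big).
\end{align*}
For compactly supported $b$ this identity is justified by mollifying $U$. It involves only derivatives of $b$, which stay bounded when $b=mx$ is cut off at a large radius, so it holds for our $b$ as well. Since $(\partial_ib_j)\geq m\,\mathrm{Id}$, we obtain
\begin{align}\label{eq:vir}
\int m|\nabla U|^2\leq C\int m\big(\inn{x}^{-2}+\eta\big)U^2.
\end{align}
Next, multiply \eqref{eq:prof} by $m\sum_n\sgn(E_n)U_ne^{in\theta}$. By Parseval's identity and \eqref{eq:vir},
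\begin{align*}
e_0\int mU^2\leq C\int m\big(\inn{x}^{-2}+\eta\big)U^2,
\end{align*}
with $C$ independent of $\veps$. Outside a large ball the right-hand side can be absorbed. Letting $\veps\to0$ gives $\inn{x}^NU\in L^2$ for every $N$. As $U$ is Lipschitz, $\eta$ decays faster than any power of $r$.

\emph{Step 2. Exponential decay.} Fix $\delta>0$ with $\delta^2\leq e_0/2$, and let $\rho_N=\sum_{j=1}^N(\delta r)^j/j!$. For $r\geq1/\delta$ we have $|\nabla\rho_N|\leq2\delta\rho_N$. Let $R\geq1/\delta$ and $W=\chi_RU$, where $\chi_R$ is smooth, vanishes for $r\leq R$ and equals $1$ for $r\geq2R$. We claim that
\begin{align}\label{eq:wt}
\int\rho_N|W_n|^2\,dx\leq C\int r^2\rho_N\,|(\Delta+E_n)W_n|^2\,dx,
\end{align}
with $C$ independent of $n$, $N$ and $R$. By Step 1 and elliptic regularity, $W_n$ lies in $H^2$ with any polynomial weight. If $E_n>0$, then \eqref{eq:wt} follows by summing \eqref{eq:carl} over $j$. If $E_n<0$, multiplication by $\rho_N\overline{W_n}$ gives
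\begin{align*}
(|E_n|-\delta^2)\int\rho_N|W_n|^2\leq\int\rho_N\,|W_n|\,|(\Delta+E_n)W_n|,
\end{align*}
which again implies \eqref{eq:wt}. Summing over $n$ and using \eqref{eq:prof}, we find
\begin{align*}
\int\rho_NW^2\leq C\int r^2\eta^2\rho_NW^2+C_R,
\end{align*}
with $C_R$ independent of $N$. For large $R$ the first term on the right is absorbed. Letting $N\to\infty$ gives $U\in L^2_{\delta/2}$, and the Lipschitz bound yields \eqref{eq:loc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}, case {\rm(B)}]
Here $\norm{\cdot}$ and $\inn{\cdot,\cdot}$ refer to $L^2(\T)$ with the normalized measure, and primes denote derivatives in $x$. With $L=\omega^2\partial_\theta^2+1$, the equation reads $U''=LU+f(U)$. Its Hamiltonian is conserved and tends to $0$ at infinity, so
\begin{align}\label{eq:ham}
\tfrac12\norm{U'}^2-\tfrac12\inn{LU,U}-\inn{\Phi(U),1}=0.
\end{align}
Let $v$ be the projection of $U$ onto $\ker L$. If $T=2\pi k_0$, then $v=A\cos(k_0\theta+\varphi)$, where $A\geq0$ and $\varphi$ depend on $x$. If $T\notin2\pi\N$, then $v=0$ and we set $A=0$. Define
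\begin{align*}
q=-c_2L^{-1}(v^2)=c_2A^2\Big(-\frac12+\frac16\cos2(k_0\theta+\varphi)\Big),\qquad y=U-v-q,\qquad\varsigma=A^2+\norm{y}_{H^1}.
\end{align*}
Then $y$ is orthogonal to $\ker L$, and $\varsigma\to0$ at infinity. The subscripts $-$ and $+$ will denote the sums of the harmonics with $E_n<0$ and with $E_n>0$.

We expand \eqref{eq:ham} using $Lq=-c_2v^2$, $\inn{v^3,1}=0$, $\inn{v^2,q}=-\frac5{24}c_2A^4$ and $\inn{v^4,1}=\frac38A^4$. The terms $c_2\inn{v^2,y}$ cancel, and we are left with
\begin{align*}
\frac12\norm{U'}^2+\frac{10c_2^2-9c_3}{96}A^4-\frac12\inn{Ly_+,y_+}=\frac12\inn{Ly_-,y_-}+O(\varsigma^{5/2}).
\end{align*}
Here $-\inn{Ly_+,y_+}\geq c\norm{y_+}_{H^1}^2$. Also, either $A=0$ or \eqref{eq:soft} holds. Therefore, for large $|x|$,
\begin{align}\label{eq:slave}
\norm{U'}+\varsigma\leq C\norm{y_-}.
\end{align}

Now $f(U)=c_2v^2+O(\varsigma^{3/2})$. Projecting the equation, we get $v''=O(\varsigma^{3/2})$ and $y_-''=Ly_--q_-''+O(\varsigma^{3/2})$. Since $q_-=-c_2\norm{v}^2$, estimate \eqref{eq:slave} gives $q_-''=O(\norm{y_-}^2)$. Thus
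\begin{align*}
y_-''=Ly_-+O(\norm{y_-}^{3/2}).
\end{align*}
The operator $L$ is positive definite on the finite-dimensional space containing $y_-$. Hence $(\norm{y_-}^2)''\geq c\norm{y_-}^2$ for large $|x|$. As $y_-\to0$, the maximum principle shows that $y_-$ decays exponentially. By \eqref{eq:slave} so does $\norm{U}_{H^1(\T)}$, which proves \eqref{eq:loc}.
\end{proof}

\appendix

\section{Analysis tools}\label{s:app}

\subsection{Division by the Helmholtz symbol}
For $E\in\R$ let $P_E(\zeta)=\zeta\cdot\zeta-E$. The first lemma is a weighted form of the classical division estimate of Malgrange and Ehrenpreis. The second is a version of the Rellich--Vekua theorem. We prove both in the form needed above.

\begin{lemma}\label{lem:div}
Let $0\leq\delta'<\delta$ and $F\in L^2_\delta(\R^d)$. Suppose that $\widehat F/P_E$ extends holomorphically to $\mathcal T_\delta$. Then the extension is the Fourier transform of a function $w$ such that
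\begin{align*}
\inn{E}\norm{w}_{L^2_{\delta'}}^2+\norm{\nabla w}_{L^2_{\delta'}}^2\leq C\norm{F}_{L^2_\delta}^2,
\end{align*}
where $C$ depends only on $d$, $\delta$ and $\delta'$.
\end{lemma}

\begin{proof}
Let $P$ be a nonzero polynomial of degree at most $2$, and let $\norm{P}$ be the Euclidean norm of its coefficients. Let $h$ be holomorphic in the ball $|\zeta|<\rho$ of $\C^d$. There is a unit vector $v$ such that $p(z)=P(zv)$ satisfies $\norm{p}\geq c\norm{P}$. Since $p$ has at most two roots, $|p|\geq c_\rho\norm{p}$ on some circle centered at $0$ of radius less than $\rho/2$. The maximum principle and the mean value inequality give
\begin{align*}
\norm{P}^2|h(0)|^2\leq C_\rho\int_{|\zeta|<\rho}|Ph|^2.
\end{align*}

Take $\delta'<\delta''<\delta$ and $\rho=\delta-\delta''$. We apply this inequality to $h=\widehat F/P_E$ around each point $\zeta=\xi+i\eta$ with $|\eta|<\delta''$. The polynomial $P_E(\zeta+\cdot)$ has norm at least $c(|P_E(\zeta)|+|\zeta|+1)\geq c'(\inn{E}^{1/2}+|\zeta|)$. Integrating in $\xi$ and using Plancherel's theorem, we get
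\begin{align*}
\int_{\R^d}\big(\inn{E}+|\xi+i\eta|^2\big)\,|h(\xi+i\eta)|^2\,d\xi\leq C\norm{F}_{L^2_\delta}^2,\qquad|\eta|<\delta''.
\end{align*}
By the Paley--Wiener theorem for tubes, $h=\widehat w$, and the left-hand side is a constant multiple of $\inn{E}\norm{e^{x\cdot\eta}w}_{L^2}^2+\norm{e^{x\cdot\eta}\nabla w}_{L^2}^2$. Finally, $e^{\delta'|x|}$ is bounded by a finite sum of such exponentials $e^{x\cdot\eta}$.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $0<\kappa<\delta$. Suppose that $w\in L^2_{\delta'}(\R^d)$ for all $\delta'<\kappa$, and that $F=(-\Delta-E)w\in L^2_\delta$. Then $\widehat w=\widehat F/P_E$ extends holomorphically to $\mathcal T_\delta$ in each of the following cases:
\begin{enumerate}
\item $E\leq-\delta^2$;
\item $E>-\kappa^2$;
\item $E=-\kappa^2$ and $\widehat F$ vanishes on $i\kappa S^{d-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The zero set of $P_E$ is $\mathcal Z=\{\xi+i\eta\ |\ \xi\cdot\eta=0,\ |\xi|^2=E+|\eta|^2\}$. In case (1) it does not meet $\mathcal T_\delta$.

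In the other cases, recall that the quotient is already holomorphic in $\mathcal T_\kappa$, and that $\nabla P_E\neq0$ away from the origin. It therefore suffices to show that $\widehat F$ vanishes at each point of $\mathcal Z$ with $\kappa\leq|\eta|<\delta$. Starting from such a point, decrease $|\xi|$ and $|\eta|$ without changing their directions. This gives a path in the complex manifold $(\mathcal Z\cap\mathcal T_\delta)\setminus\{0\}$ which ends in $\mathcal T_\kappa$ in case (2), and on $i\kappa S^{d-1}$ in case (3).

The restriction of $\widehat F$ to $\mathcal Z$ vanishes near the endpoint. In case (2) this holds because $\widehat F=P_E\widehat w$ there. In case (3) it holds because the sphere is a totally real submanifold of $\mathcal Z$ of maximal dimension. Analytic continuation along the path concludes the proof.
\end{proof}

\subsection{The Helmholtz equation}\label{s:helm}
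For $\xi>0$, let $G^\xi$ be convolution with the incoming fundamental solution of $-\Delta-\xi^2$. For $h\in C_c^\infty(\R^d)$ there is a smooth function $b$ on $S^{d-1}$ such that
\begin{align}\label{eq:far}
G^\xi h(r\nu)=r^{-\frac{d-1}2}\big(b(\nu)e^{-i\xi r}+O(r^{-1})\big).
\end{align}
The estimate of Agmon and H\"ormander \cite{AH76}, combined with scaling, gives the following. For every $\xi_*>0$ there is $C$ such that
\begin{align}\label{eq:AH}
\sup_{R\geq1}\frac1R\int_{|x|<R}|G^\xi h|^2\,dx\leq\frac C{\xi^2}\norm{\inn{x}h}_{L^2}^2,\qquad\xi\geq\xi_*.
\end{align}
For $b\in C^\infty(S^{d-1})$, stationary phase gives, with a constant $c=c(d,\xi)\neq0$,
\begin{align}\label{eq:herg}
\int_{S^{d-1}}e^{i\xi r\nu\cdot\nu'}b(\nu')\,d\nu'=r^{-\frac{d-1}2}\big(c\,b(\nu)e^{i\xi r}+\overline c\,b(-\nu)e^{-i\xi r}+O(r^{-1})\big).
\end{align}
When $d=1$, all three statements follow from the explicit formulas.

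Finally, we use the Carleman estimate of \cite[Section 14.7]{Hor83}. For $E>0$, $j>0$ and $w\in C_c^\infty(\R^d\setminus\{0\})$,
\begin{align}\label{eq:carl}
2jE\int|x|^j|w|^2\,dx\leq\int|x|^{j+2}\,|(\Delta+E)w|^2\,dx.
\end{align}
To check it, set $r=e^s$ and $y=r^{(j+d-2)/2}w$. The right-hand side becomes $\norm{(\mathcal S-j\partial_s)y}_{L^2(\R\times S^{d-1})}^2$, where $\mathcal S$ is the sum of $\partial_s^2+\Delta_{S^{d-1}}+Ee^{2s}$ and a real constant. The cross term in this square is the left-hand side. By density, \eqref{eq:carl} extends to functions that vanish near $0$ and lie in $H^2$ with every polynomial weight.

\end{document}
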